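\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[text={445pt,630pt},centering,a4paper]{geometry}
\usepackage{mathtools,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newlist{propenum}{enumerate}{1}
\setlist[propenum]{label=(\roman*)}
\numberwithin{equation}{section}

\DeclareMathOperator{\diag}{Diag}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Eloc}{\mathbf{E}}
\newcommand{\un}{\mathbf{1}}
\newcommand{\Cinf}{C_\star}
\newcommand{\cn}{\mathcal{N}}

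\title[Optimal vaccination without convexity or symmetry]{Effective reproduction number:
approximating optimal vaccination without convexity or symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the least cost $\Cinf$ at which a perfect vaccine can bring the effective
reproduction number of a metapopulation model down to a prescribed level. The known
approaches to this problem rely on convexity or on symmetric contacts. We treat an arbitrary
non-negative next-generation matrix. We give a randomized algorithm whose output always meets
the prescribed level exactly, and whose expected cost is at most
$e^{O(\sqrt{\log n})}(\Cinf+1/n)$. Here $n$ is any integer bounding the number of
sub-populations and the logarithms of the normalized entries, and the running time is
polynomial in $n$ and in the size of the input. A constant factor cannot be reached unless
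$\mathrm{NP}\subset\mathrm{BPP}$. The proof rounds a linear program describing the
sub-populations three at a time. As a by-product, we obtain subpolynomial approximation
ratios for several cut problems in directed graphs.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Herd immunity in metapopulation models}

Deciding whom to vaccinate in a population made of $N$ groups comes down to a question about
the Perron root of a matrix. Let $K$ be an $N\times N$ matrix with non-negative entries, let
$\Delta=[0,1]^N$, and write $\rho$ for the spectral radius. For $\eta\in\Delta$, set:
\[
  R_e(\eta)=\rho\big(K\cdot\diag(\eta)\big)
  \quad\text{and}\quad
  C(\eta)=\sum_{i=1}^N \mu_i\,(1-\eta_i),
\]
where $\mu$ is a probability vector. Given a level $\ell>0$, one wishes to compute:
\begin{equation}\label{eq:problem}
  \Cinf(\ell)=\min\{C(\eta)\,\colon\, \eta\in\Delta,\ R_e(\eta)\leq \ell\},
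\end{equation}
together with a minimizer.

In epidemiological terms, $K$ is the next-generation matrix: $K_{ij}$ counts the cases in
sub-population $i$ caused on average by one case in sub-population $j$. The number $\mu_i$ is
the relative size of sub-population $i$, and $\eta_i$ is the share of it which is \textbf{left
unvaccinated}. Thus $C(\eta)$ is the vaccination coverage, $R_e(\eta)$ is the \emph{effective
reproduction number}, and $R_0=\rho(K)$ is the \emph{basic reproduction number}. The value
$\Cinf(1)$ is the critical vaccination fraction of Hill and Longini~\cite{HL}. The graph of
$\Cinf$ is the Pareto frontier studied by Delmas, Dronnier and Zitt~\cite{DDZ}, whose notation
we follow.

\subsection{Convexity and its limits}

Efficient methods for~\eqref{eq:problem} have mostly been sought through convexity. The
function $R_e$ is convex when $K$ is diagonally symmetrizable with non-negative spectrum, see
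Cairns~\cite{Cairns} and~\cite{DDZ}, and when $K^{-1}$ is an M-matrix, see
Friedland~\cite{Friedland}. For positive definite mixing, Ma, Liu and Olshevsky~\cite{MLO} give
a semidefinite formulation. Hill and Longini conjectured that a non-negative spectrum is enough
for convexity, but \cite[Section~5.1]{DDZ} contains a counter-example with $N=3$.

For every $K$, Kingman's theorem~\cite{Kingman} makes $\log R_e$ a convex function of
$(\log\eta_i)_i$. This is the basis of the geometric programs of Preciado \emph{et
al.}~\cite{Preciado} and of Smith and Bullo~\cite{SB}, which apply to costs that are convex in
the logarithmic variables. The coverage $1-\eta_i$ is instead concave in $\log\eta_i$, and it
stays bounded as $\log\eta_i$ goes to $-\infty$. These methods therefore do not
solve~\eqref{eq:problem}.

Without convexity, the closest result is due to Saha, Adiga, Prakash and
Vullikanti~\cite{Saha}. For \emph{undirected} networks, they remove vertices or edges at
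$O(\log N)$ times the optimal cost, and exceed the level by a factor $1+\varepsilon$. Their
proof counts closed walks of logarithmic length, and it needs symmetry: a directed network may
have no closed walk that short.

\subsection{Approximation of the Pareto frontier}

Our main result asks nothing of $K$ beyond non-negativity. The data $K$, $\mu$ and $\ell$ are
assumed to be rational and written in binary.

\begin{theorem}\label{th:main}
There exist an absolute constant $A$ and a randomized algorithm with the following property.
Let $K$ be an $N\times N$ matrix with non-negative entries, $\mu$ a probability vector and
$\ell>0$. Let $n\geq 3$ be an integer such that $N\leq n$ and $K_{ij}\leq 2^n\ell$ for all
$i,j$. In time polynomial in $n$ and in the size of the input, the algorithm returns
$\eta\in\Delta$ such that:
\begin{equation}\label{eq:main}
  R_e(\eta)\leq\ell \quad\text{always, and}\quad
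  \E[C(\eta)]\leq e^{A\sqrt{\log n}}\left(\Cinf(\ell)+\frac1n\right).
\end{equation}
\end{theorem}

The factor in~\eqref{eq:main} is smaller than every power of $n$, and the level $\ell$ is not
relaxed. To our knowledge, no subpolynomial guarantee has been published for general
matrices. The term $1/n$ comes from a discretization. It can be dropped when the sizes $\mu_i$
and the gap $1-\ell/R_0$ are at least inverse polynomial, see Corollary~\ref{cor:pure}.

The theorem contains some well-studied graph problems as limiting cases. We deduce in
Section~\ref{sec:graphs} an approximation ratio $e^{O(\sqrt{\log N})}$ for removing all the
negative cycles of a directed graph with polynomially bounded lengths and costs. The same ratio
follows for length-bounded cuts, where the ratio of Baier \emph{et al.}~\cite{Baier} is
$O(N^{2/3})$. It also follows for removing all paths with $k$ arcs from an acyclic graph, where
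the ratio of Kalantarzadeh, Klein and Reis~\cite{KKR} is $0.549(k+1)$.

In the other direction, the factor in~\eqref{eq:main} cannot be replaced by a constant unless
$\mathrm{NP}\subset\mathrm{BPP}$, see Proposition~\ref{prop:hard}. We do not know whether a
power of $\log n$ can be reached. Theorem~\ref{th:main} is an asymptotic statement: both $A$ and
the degree of the polynomial are large.

\subsection{From local laws to a global strategy}

Take $\ell=1$. A vector $p\in\R^N$, called a \emph{potential}, certifies that $R_e(\eta)\leq1$
when $\eta_i\sum_jK_{ij}e^{p_j}\leq e^{p_i}$ for all $i$. One thus looks for a potential which
allows $\eta_i=1$ at most indices. We first solve a linear program of Sherali--Adams
type~\cite{SA}. It returns the laws of a fictitious random potential on all sets of three
sub-populations. These laws need not come from a single law on $\R^N$, so the potential cannot
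be sampled. Its mean is well defined, but may be useless.

\begin{example}[Oriented cycle]
Let $K_{i,i+1}=2$ with indices modulo $N$, the other entries being zero, and let $\mu_i=1/N$.
The potential $p_i=-i\log2$, for $1\leq i\leq N$, requires vaccination only at $i=N$, at a cost
less than $1/N$. The mean of its $N$ rotations is constant, and requires the coverage $1/2$.
\end{example}

We replace the mean by a truncated version of the conditional value-at-risk of Rockafellar and
Uryasev~\cite{RU}. It has a tail parameter $\Lambda$ and a truncation height $r$, and it yields
a good potential when both are small. The key step, Lemma~\ref{lem:split}, recovers such a
functional from two others by a minimum over centers, in the spirit of McShane's extension
formula~\cite{McShane}. The first of the two has a much smaller $r$. The second has a much
larger $\Lambda$, but a small weight.

Instead of averaging the two, we alternate between them in layers, so that the second one is
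rarely in use. The idea comes from laminates in the calculus of variations~\cite{Muller}. Our
laminates are minima of linear functions of $e^p$, which makes them compatible with the sums
$\sum_jK_{ij}e^{p_j}$. Centers are selected with the exponential shifts of Miller, Peng and
Xu~\cite{MPX}. Each step of the resulting recursion loses a constant factor, and there are
$O(\sqrt{\log n})$ steps.

\subsection{Structure of the paper}

Section~\ref{sec:setting} collects elementary facts on potentials. The linear program is
introduced in Section~\ref{sec:LP}, where Theorem~\ref{th:main} is reduced to a rounding
theorem. The truncated functionals are studied in Section~\ref{sec:Q}, and the two random
operations in Section~\ref{sec:random}. The rounding theorem is proved in
Section~\ref{sec:rounding}. Section~\ref{sec:conseq} gives the consequences and the lower bound.

\section{Setting, notations and previous results}\label{sec:setting}

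\subsection{Conventions}

We write $[N]=\{1,\ldots,N\}$ and $\un$ for the vector with all entries equal to $1$.
Logarithms are natural, with $\log 0=-\infty$. Inequalities between vectors or matrices hold
entrywise. Dividing $K$ by $\ell$, we assume up to the end of Section~\ref{sec:rounding} that:
\[
  \ell=1,\qquad n\geq3,\qquad N\leq n\qquad\text{and}\qquad 0\leq K_{ij}\leq 2^n .
\]

We use the following classical facts on a non-negative square matrix $T$,
see~\cite[Chapters~1 and~8]{HJ}. The number $\rho(T)$ is a non-decreasing function of the
entries, and $\rho(TD)=\rho(DT)$ for every diagonal matrix $D$. If $Tv\leq\lambda v$ for a
vector $v$ with positive entries, then $\rho(T)\leq\lambda$. Finally, the product of the entries
of $T$ along a cycle with $m$ arcs is at most $\rho(T)^m$.

\subsection{Potentials and their defects}

The \emph{defect} at $i\in[N]$ of a potential $p\in\R^N$ is:
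\[
  \partial_i p=\max\Big(0,\ \log\sum_{j}K_{ij}\,e^{p_j-p_i}\Big).
\]
Adding a constant to $p$ does not change its defects.

\begin{lemma}\label{lem:defect}
Let $p,q\in\R^N$ and $i\in[N]$.
\begin{propenum}
\item\label{it:strategy} The strategy $\eta=(e^{-\partial_jp})_{j\in[N]}$ satisfies
  $R_e(\eta)\leq1$ and $1-\eta_i\leq\min(1,\partial_ip)$.
\item\label{it:compare} If $q_j\leq p_j+\varepsilon$ for all $j$ and $q_i\geq p_i-\varepsilon$,
  with $\varepsilon\geq 0$, then $\partial_iq\leq\partial_ip+2\varepsilon$.
\end{propenum}
\end{lemma}

\begin{proof}
With $v_j=e^{p_j}$, we have $\diag(\eta)Kv\leq v$, and so $R_e(\eta)\leq1$. The second half
of~\ref{it:strategy} is the inequality $1-e^{-y}\leq\min(1,y)$. For~\ref{it:compare}, note that
$q_j-q_i\leq p_j-p_i+2\varepsilon$ for all $j$.
\end{proof}

Taking $\varepsilon=0$ in~\ref{it:compare}, we see that the defect at $i$ of a minimum of
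potentials is at most the defect at $i$ of any of them which attains the minimum at $i$.

\section{A linear relaxation}\label{sec:LP}

\subsection{Local models}

Let $\mathcal V$ be the set of integer powers of $1+1/n$ which lie in $[1,2^{3n^2}]$, and let
$\mathcal Y=\{0,1/n,\ldots,1\}$. In the next definition, $V_i$ stands for $e^{p_i}$ and $Y_i$
for $\eta_i$.

\begin{definition}[Local model]
A \emph{local model} assigns to each non-empty set $I\subset[N]$ with at most three elements a
law for $(V_i,Y_i)_{i\in I}$ on $(\mathcal V\times\mathcal Y)^I$. These laws must be consistent
under taking marginals, and must satisfy, for all $a,i\in[N]$:
\begin{equation}\label{eq:local}
  Y_i\sum_{j}K_{ij}\,\Eloc\big[V_j\,\big|\,V_a,Y_a,V_i,Y_i\big]\leq V_i
  \quad\text{almost surely.}
\end{equation}
Its \emph{coverage vector} $x$ is given by $x_i=\Eloc[1-Y_i]$.
\end{definition}

The symbol $\Eloc$ denotes expectation under the local laws, and is only applied to functions of
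at most three indices. In particular, the $j$-th term of~\eqref{eq:local} is computed under the
law attached to $\{a,i,j\}$. We keep the symbols $\E$ and $\P$ for the randomness of the algorithm.

After multiplication by the probability of a value of $(V_a,Y_a,V_i,Y_i)$,
Condition~\eqref{eq:local} is a linear inequality in the local laws. The set $\mathcal V$ has
$O(n^3)$ elements, each being a rational number of polynomial length. A local model which
minimizes $\sum_i\mu_ix_i$ can thus be found in polynomial time by linear programming.

\begin{lemma}\label{lem:relax}
For every $\eta\in\Delta$ such that $R_e(\eta)\leq1$, there is a local model such that
$x_i\leq1-\eta_i+3/n$ for all $i$.
\end{lemma}

\begin{proof}
Set $T=\frac{n}{n+1}\diag(\eta)K$. Since $\rho(T)\leq n/(n+1)$, the vector
$w=\sum_{k\geq0}T^k\un$ is well defined, and it satisfies $w\geq\un$ and $Tw\leq w$. Every
eigenvalue of $\mathrm{Id}-T$ has modulus at least $1/(n+1)$, and every entry has modulus at
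most $2^n$. Cramer's rule for $(\mathrm{Id}-T)w=\un$ gives:
\[
  w_i\leq N!\;2^{nN}(n+1)^N\leq 2^{3n^2}.
\]
Let $V_i$ be the largest element of $\mathcal V$ not exceeding $w_i$, so that
$w_i\leq(1+1/n)V_i$. Then:
\[
  \eta_i(KV)_i\leq\eta_i(Kw)_i\leq(1+1/n)\,w_i\leq(1+1/n)^2\,V_i .
\]
Let $Y_i$ be the largest element of $\mathcal Y$ not exceeding $(1+1/n)^{-2}\eta_i$. We have
$Y_i\geq\eta_i-3/n$ and $Y_i(KV)_i\leq V_i$. The Dirac masses at these values form the required
local model.
\end{proof}

\subsection{The rounding theorem}

The converse of Lemma~\ref{lem:relax} holds, on average, up to a subpolynomial factor.

\begin{theorem}[Rounding]\label{th:round}
There is an absolute constant $A'$ such that, for every local model, there exists a random
potential $p$ satisfying:
\begin{equation}\label{eq:round}
  \E\big[\min(1,\partial_ip)\big]\leq e^{A'\sqrt{\log n}}\Big(x_i+\frac1n\Big)
  \quad\text{for all } i\in[N].
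\end{equation}
If the local model is rational, then the entries of $p$ can be sampled to within $1/n$ in
polynomial time. They are bounded by a polynomial in $n$.
\end{theorem}

\begin{remark}
The bound~\eqref{eq:round} holds for each sub-population separately, and does not involve $\mu$.
Lemma~\ref{lem:relax} and Theorem~\ref{th:round} therefore describe the convex hull of the
coverages $\{\un-\eta\,\colon R_e(\eta)\leq1\}$, up to the stated errors, by a linear program
of polynomial size.
\end{remark}

The proof of Theorem~\ref{th:round} occupies Sections~\ref{sec:Q} to~\ref{sec:rounding}. We
first deduce the main result from it.

\begin{proof}[Proof of Theorem~\ref{th:main}]
Compute a local model which minimizes $\sum_i\mu_ix_i$. By Lemma~\ref{lem:relax}, the minimum is
at most $\Cinf(1)+3/n$. Sample $p$ as in Theorem~\ref{th:round}, and compute positive rational
numbers $v_i$ such that $|\log v_i-p_i|\leq2/n$. Return $\eta_i=\min(1,v_i/(Kv)_i)$, with
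$\eta_i=1$ if $(Kv)_i=0$. This is the strategy attached to the potential $\log v$ in
Lemma~\ref{lem:defect}. That lemma gives $R_e(\eta)\leq1$ and
$1-\eta_i\leq\min(1,\partial_ip)+4/n$. Hence:
\[
  \E[C(\eta)]\leq e^{A'\sqrt{\log n}}\Big(\Cinf(1)+\frac4n\Big)+\frac4n .
\]
As $\log n\geq1$, we obtain~\eqref{eq:main} with $A=A'+\log 8$.
\end{proof}

\section{Truncated tail functionals}\label{sec:Q}

From now on, a local model is fixed and we write $P_i=\log V_i$. We also fix an integer $B$ and
a number $\tau$ such that:
\[
  64\,e^{\sqrt{\log n}}\leq B\leq 65\,e^{\sqrt{\log n}}\quad\text{and}\quad \tau=1/B .
\]
Since $e^z\geq1+z^2/2$ for $z\geq0$, we have:
\begin{equation}\label{eq:B}
  B\geq 8(\log n+5).
\end{equation}

\subsection{Truncated excess}

Let $s(z)=\log(1+e^z)$. This function is increasing and $1$-Lipschitz, and it satisfies
$\max(0,z)\leq s(z)\leq e^z$. For $r\geq1$, $a,i\in[N]$ and $t\in\R$, set:
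\[
  H_r(a,i;t)=\Eloc\big[\min\big(r,\ s(P_i-P_a-t)\big)\big].
\]
This is a continuous non-increasing function of $t$, with limit $r$ at $-\infty$ and $0$ at
$+\infty$. The next lemma contains all that we use about consistency on triples and about
Condition~\eqref{eq:local}.

\begin{lemma}\label{lem:H}
Let $a,b,i\in[N]$ and $t,t'\in\R$.
\begin{propenum}
\item\label{it:triangle} We have $H_r(a,i;t+t')\leq H_r(a,b;t)+H_r(b,i;t')$.
\item\label{it:window} For $1\leq r'\leq r$ and $d\geq0$, omitting the pair $(a,i)$, we have:
\[
  H_r(t)\leq\frac{r}{r'}\,H_{r'}(t)
  \quad\text{and}\quad
  H_r(t)\leq\Big(1+\frac{d}{r'}\Big)H_{r'}(t)+H_r(t+d).
\]
\item\label{it:jensen} Suppose that the $i$-th row of $K$ is not zero, and let $q\in\R^N$. Set
$\sigma=\log\sum_jK_{ij}e^{q_j}$ and $\theta_j=K_{ij}e^{q_j-\sigma}$, so that
$\sum_j\theta_j=1$. For all $u\in\R$, we have:
\[
  \sum_j\theta_j\,H_r(a,j;q_j-u)\leq H_r(a,i;\sigma-u)+2r\,x_i .
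\]
\end{propenum}
\end{lemma}

\begin{proof}
The function $s$ is subadditive, as $1+e^{z+z'}\leq(1+e^z)(1+e^{z'})$. So is $\min(r,s)$.
Integrating under the law attached to $\{a,b,i\}$ gives~\ref{it:triangle}.

The first inequality of~\ref{it:window} follows from $\min(r,s)\leq(r/r')\min(r',s)$. The
second one follows from:
\[
  \min(r,s(z))\leq\Big(1+\frac d{r'}\Big)\min(r',s(z))+\min(r,s(z-d)).
\]
This is clear if $s(z)\leq r'$. Otherwise, the first term on the right is at least $d$, and we
use $s(z)\leq d+s(z-d)$.

We turn to~\ref{it:jensen}. The function $g(w)=\min(r,\log(1+w))$ is concave and non-decreasing
on $\R_+$, and we set $g(+\infty)=r$. Let $\bar V_j$ be the conditional expectation
in~\eqref{eq:local}. We apply Jensen's inequality first to this conditional expectation and
then to the weights $\theta_j$. Using~\eqref{eq:local} in the last step, we get:
\begin{align*}
  \sum_j\theta_j\,H_r(a,j;q_j-u)
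  &\leq\Eloc\Big[\sum_j\theta_j\;g\big(e^{u-q_j}\,\bar V_j/V_a\big)\Big]\\
  &\leq\Eloc\Big[g\Big(e^{u-\sigma}\sum_jK_{ij}\bar V_j/V_a\Big)\Big]
  \leq\Eloc\Big[g\Big(\frac{e^{u-\sigma}\,V_i}{Y_i\,V_a}\Big)\Big].
\end{align*}
For $w>0$ and $y\in[0,1]$, we have $g(w/y)\leq g(w)+\min(r,\log(1/y))$. Moreover, we have
$\min(r,\log(1/y))\leq2r(1-y)$, as one sees by treating $y\geq1/2$ and $y<1/2$ separately.
This proves~\ref{it:jensen}.
\end{proof}

\subsection{The functionals and their defects}

A \emph{type} is a pair $\nu=(\Lambda,r)$ with $2\leq\Lambda\leq2Bn$ and
$r\in\{B^4,B^5,\ldots\}$. We set $G_\nu=\Lambda H_r$ and:
\begin{align*}
  Q^+_\nu(a,i)&=\min\{t+G_\nu(a,i;t)\,\colon\,t\in\R,\ G_\nu(a,i;t)\leq\tau r\},\\
  Q^-_\nu(a,i)&=\min\{t+G_\nu(a,i;t)\,\colon\,t\in\R,\ G_\nu(a,i;t)\leq2\tau r\}.
\end{align*}
In both cases the constraint defines a closed half-line which is bounded from below, so the
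minimum is attained. Clearly $Q^-_\nu\leq Q^+_\nu$. Up to the smoothing and the truncation, both
quantities are the mean of $P_i-P_a$ over its upper tail of probability $1/\Lambda$.

Since $G_\nu(i,i;\log\Lambda)\leq1\leq\tau r$, we deduce from~\eqref{eq:B} that:
\begin{equation}\label{eq:diag}
  Q^+_\nu(i,i)\leq\log\Lambda+1\leq B .
\end{equation}

\begin{definition}[Regular pair]
The pair $(a,i)$ is \emph{regular} for $\nu$ if the minimum defining $Q^-_\nu(a,i)$ is attained
at some $t$ such that $G_\nu(a,i;t)\leq\tau r/2$. In this case, $Q^-_\nu(a,i)=Q^+_\nu(a,i)$.
\end{definition}

For a fixed center $a$, we view $Q^+_\nu(a,\cdot)$ as a potential. Its defect at a regular pair
is controlled by the coverage vector.

\begin{lemma}\label{lem:Qdefect}
If $(a,i)$ is regular for $\nu=(\Lambda,r)$ and $\Lambda x_i<\tau/4$, then:
\[
  \partial_i\,Q^+_\nu(a,\cdot)\leq2\Lambda r\,x_i .
\]
\end{lemma}

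\begin{proof}
We may assume that the $i$-th row of $K$ is not zero. Set $q_j=Q^+_\nu(a,j)$ and
$\varepsilon=2\Lambda rx_i$, so that $\varepsilon<\tau r/2$. For every $j$ and every
$u\in[0,\tau r]$, we have $G_\nu(a,j;q_j-u)\geq u$. Indeed, otherwise $t=q_j-u$ would be
admissible in the definition of $Q_\nu^+(a,j)$, with a value less than $q_j$. With
$\sigma=\log\sum_jK_{ij}e^{q_j}$, Lemma~\ref{lem:H}~\ref{it:jensen} then gives:
\begin{equation}\label{eq:u}
  u\leq G_\nu(a,i;\sigma-u)+\varepsilon\quad\text{for all } u\in[0,\tau r].
\end{equation}

By regularity, we can write $q_i=t+g$ with $g=G_\nu(a,i;t)\leq\tau r/2$. Suppose that
$\sigma>q_i+\varepsilon$, and take $u=\min(\tau r,\sigma-t)$. Then $u>g+\varepsilon$. On the
other hand $\sigma-u\geq t$, so~\eqref{eq:u} gives $u\leq g+\varepsilon$. This contradiction
shows that $\sigma\leq q_i+\varepsilon$, which is the claim.
\end{proof}

\subsection{Splitting a type}

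The type $\nu=(\Lambda,r)$ is \emph{terminal} if $r=B^4$ or $\Lambda\geq n$. Otherwise, its two
\emph{children} are the types:
\[
  \nu_0=(2\Lambda,\ \tau r)\quad\text{and}\quad\nu_1=(2B\Lambda,\ r).
\]
The next lemma is a triangle inequality between a type and its children. Near equality in it
forces regularity.

\begin{lemma}[Splitting]\label{lem:split}
Let $\nu=(\Lambda,r)$ be a non-terminal type and let $a,i\in[N]$. For $b\in[N]$, set:
\begin{equation}\label{eq:f}
  f(b)=Q^+_\nu(a,b)+(1-\tau)\,Q^-_{\nu_0}(b,i)+\tau\,Q^-_{\nu_1}(b,i).
\end{equation}
\begin{propenum}
\item\label{it:lower} We have $f(b)\geq Q^-_\nu(a,i)$.
\item\label{it:regular} If $f(b)\leq Q^-_\nu(a,i)+\tau^2r/8$, then $(b,i)$ is regular for both
  $\nu_0$ and $\nu_1$.
\end{propenum}
\end{lemma}

\begin{proof}
We omit the pair $(b,i)$ from the notation $H$. Let $t_0$ and $t_1$ attain the minima defining
$Q^-_{\nu_0}(b,i)$ and $Q^-_{\nu_1}(b,i)$. These minima equal $t_0+g_0$ and $t_1+g_1$, where:
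\[
  g_0=2\Lambda H_{\tau r}(t_0)\leq2\tau^2r
  \quad\text{and}\quad
  g_1=2B\Lambda H_r(t_1)\leq2\tau r .
\]
We claim that $t=\min(t_0,t_1)$ satisfies:
\begin{equation}\label{eq:claim}
  \Lambda H_r(t)\leq\tau r
  \quad\text{and}\quad
  t+\Lambda H_r(t)\leq(1-\tau)t_0+\tau t_1+\frac{g_0+\tau g_1}{2}\cdot
\end{equation}
If $t_1\leq t_0$, then $\Lambda H_r(t)=\tau g_1/2$ and both inequalities are clear. Suppose that
$t_0<t_1$. We apply Lemma~\ref{lem:H}~\ref{it:window} with $r'=\tau r$ and $d=t_1-t_0$. Its
first part gives $\Lambda H_r(t_0)\leq Bg_0/2\leq\tau r$. Its second part gives:
\[
  \Lambda H_r(t_0)\leq\frac{g_0}{2}+\frac{g_0}{2\tau r}\,(t_1-t_0)+\frac{\tau g_1}{2}
  \leq\tau(t_1-t_0)+\frac{g_0+\tau g_1}{2}\cdot
\]
This proves~\eqref{eq:claim}.

Now let $t'$ attain the minimum defining $Q^+_\nu(a,b)$. By
Lemma~\ref{lem:H}~\ref{it:triangle}, we have:
\[
  G_\nu(a,i;t'+t)\leq G_\nu(a,b;t')+\Lambda H_r(t)\leq2\tau r .
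\]
Thus $t'+t$ is admissible in the definition of $Q^-_\nu(a,i)$. Using~\eqref{eq:claim} and
$\tau\leq1/4$, we obtain:
\[
  Q^-_\nu(a,i)\leq Q^+_\nu(a,b)+t+\Lambda H_r(t)\leq f(b)-\frac{g_0+\tau g_1}{4}\cdot
\]
This gives~\ref{it:lower}. Under the assumption of~\ref{it:regular}, it also gives
$g_0+\tau g_1\leq\tau^2r/2$. Hence $g_0\leq\tau(\tau r)/2$ and $g_1\leq\tau r/2$, which are the
two regularity conditions.
\end{proof}

\section{Two random operations}\label{sec:random}

In this section, $M\geq B$ is a real number. We measure a defect $y\geq 0$ by:
\[
  \gamma_M(y)=\min(1,y)+y/M .
\]
This function is non-decreasing and subadditive in $y$, and non-increasing in $M$.

\subsection{Lamination}

Let $p$ and $q$ be potentials. If $q$ has a large defect at $i$, then so may $(1-\tau)p+\tau q$.
We construct a random approximation of this average which inherits the defect of $q$ only with
probability of order $\tau$. Let $U$ be uniform on $[0,BM]$, and set:
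\begin{equation}\label{eq:L}
  S(z)=\min_{m\in\Z}\big(mM+s(z-mBM)\big)
  \quad\text{and}\quad
  L(z_0,z_1)=z_0+S(z_1-z_0+U)-\tau U .
\end{equation}
The function $S$ is a rounded staircase with steps of height $M$. It is non-decreasing and
$1$-Lipschitz, and it satisfies $S(z+BM)=S(z)+M$. We write $L(p,q)$ for the potential
$(L(p_j,q_j))_{j\in[N]}$.

\begin{lemma}[Lamination]\label{lem:lam}
Let $z_0,z_1\in\R$, let $p,q\in\R^N$ be deterministic, and let $i\in[N]$.
\begin{propenum}
\item\label{it:approx} We have $0\leq L(z_0,z_1)-(1-\tau)z_0-\tau z_1\leq2M$.
\item\label{it:lamdefect} We have
  $\E\big[\gamma_M(\partial_iL(p,q))\big]\leq\gamma_M(\partial_ip)+3\tau\,\gamma_M(\partial_iq)$.
\end{propenum}
\end{lemma}

\begin{proof}
Since $s(u)\geq\tau u$ for all $u$, we have $S(z)\geq\tau z$. The choice
$m=\lceil z/(BM)\rceil$ gives $S(z)\leq\tau z+M+\log2$. Taking $z=z_1-z_0+U$
proves~\ref{it:approx}.

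For~\ref{it:lamdefect}, we start from the identity:
\begin{equation}\label{eq:minlin}
  e^{L(z_0,z_1)}=\min_{m\in\Z}\ e^{mM-\tau U}\big(e^{z_0}+e^{U-mBM}\,e^{z_1}\big).
\end{equation}
It shows that $L$ is non-decreasing in each variable and that
$L(z_0+t,z_1+t)=L(z_0,z_1)+t$. Set $y_0=\partial_ip$ and $y_1=\partial_iq$. A sum of minima is at
most the minimum of the sums, so~\eqref{eq:minlin} yields:
\[
  \log\sum_jK_{ij}\,e^{L(p_j,q_j)}\leq L(p_i+y_0,\,q_i+y_1)\leq y_0+L(p_i,\,q_i+y_1).
\]
Therefore $\partial_iL(p,q)\leq y_0+Z$, where $Z=S(W+y_1)-S(W)$ and $W=q_i-p_i+U$. It remains to
show that $\E[\gamma_M(Z)]\leq3\tau\gamma_M(y_1)$.

The function $S(z)-\tau z$ has period $BM$, and $W$ is uniform on an interval of that length. It
follows that $\E[Z]=\tau y_1$. If $y_1\leq1$, we conclude that
$\E[\gamma_M(Z)]\leq\tau\gamma_M(y_1)$.

Suppose that $y_1>1$. By periodicity, we may assume that $W$ is uniform on $[M-BM,M]$. On this
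interval, every term of the minimum defining $S(W)$ is non-negative. This is obvious for
$m\geq0$, and for $m\leq-1$ the term is at least $W-m(BM-M)\geq0$. Hence
$Z\leq S(W+y_1)\leq e^{W+y_1}$. So $Z\leq e^{-M}\leq\tau$ unless $W>-M-y_1$, an event of
probability at most $(2M+y_1)/(BM)$. We get $\E[\min(1,Z)]\leq3\tau+\tau y_1/M$, and then:
\[
  \E[\gamma_M(Z)]\leq3\tau+2\tau y_1/M\leq3\tau\,\gamma_M(y_1). \qedhere
\]
\end{proof}

\subsection{Exponential shifts}

Let $\mathcal E_1,\ldots,\mathcal E_N$ be independent exponential variables with mean $1$, and
set:
\begin{equation}\label{eq:xi}
  \xi_b=M\min(\mathcal E_b,\log n).
\end{equation}
The following is a truncated form of an observation from~\cite{MPX}.

\begin{lemma}\label{lem:shift}
For a deterministic function $f\colon[N]\to\R$, the random set:
\begin{equation}\label{eq:N}
  \cn=\Big\{b\in[N]\,\colon\,f(b)-\xi_b\leq\min_{b'}\big(f(b')-\xi_{b'}\big)+4M\Big\}
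\end{equation}
has expected cardinality at most $2e^4$.
\end{lemma}

\begin{proof}
The case $N=1$ is trivial. Fix $b$, condition on the other shifts, and define $z$ by
$Mz=f(b)-\min_{b'\neq b}(f(b')-\xi_{b'})$. If $b\in\cn$, then $\mathcal E_b\geq z-4$. When
$z\geq\log n$, this has probability at most $e^4/n$. When $z<\log n$, it has probability at most
$e^4$ times that of the event $\{\mathcal E_b>z\}$, on which $b$ is the only minimizer of
$f-\xi$. Thus:
\[
  \P(b\in\cn)\leq e^4/n+e^4\,\P(b\text{ is the only minimizer of } f-\xi).
\]
We conclude by summing over $b$, as $N\leq n$.
\end{proof}

\section{Proof of the rounding theorem}\label{sec:rounding}

\subsection{The construction}

Let $J$ be the least integer such that $J\geq4$ and $B^{J-1}\geq32n^2$. The \emph{root} is the
type $\nu_\star=(2,B^J)$. We only consider the types obtained from it by repeatedly taking a child
of a non-terminal type. The \emph{height} $h(\nu)$ is the largest number of such steps leading
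from $\nu$ to a terminal type.

A sequence of steps from the root contains at most $J-4$ steps $\nu\to\nu_0$ and at most
$1+\log n/\log B$ steps $\nu\to\nu_1$. Since $B\geq 32$ and $\log B\geq\sqrt{\log n}$, we have
$J\leq4+2\sqrt{\log n}$, and so:
\begin{equation}\label{eq:height}
  h(\nu_\star)\leq1+3\sqrt{\log n}.
\end{equation}
A type is determined by the numbers of steps of each kind, so there are $O(\log n)$ types.

To the type $\nu=(\Lambda,r)$ we attach the number $M_\nu=\tau^3r$, which is at least $B$. For each
non-terminal $\nu$, we draw a function $L_\nu$ as in~\eqref{eq:L} and shifts
$(\xi_{\nu,b})_{b\in[N]}$ as in~\eqref{eq:xi}, both with $M=M_\nu$. All these draws are
independent. We define random $N\times N$ matrices $\Phi_\nu$ by induction on the height. If
$\nu$ is terminal, then $\Phi_\nu=Q^+_\nu$. Otherwise:
\begin{equation}\label{eq:Phi}
  \Phi_\nu(a,i)=\min_{b\in[N]}\Big\{Q^+_\nu(a,b)-\xi_{\nu,b}
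  +L_\nu\big(\Phi_{\nu_0}(b,i),\,\Phi_{\nu_1}(b,i)\big)\Big\}.
\end{equation}
The potential in Theorem~\ref{th:round} is $p=\Phi_{\nu_\star}(1,\cdot)$.

No type is a descendant of itself, as $\Lambda$ increases at each step. Hence the shifts of $\nu$,
the function $L_\nu$ and the pair $(\Phi_{\nu_0},\Phi_{\nu_1})$ are mutually independent.

\subsection{Accuracy}

\begin{lemma}\label{lem:acc}
For every type $\nu=(\Lambda,r)$ and every outcome of the draws, we have:
\[
  Q^-_\nu-\tau^2r/2\leq\Phi_\nu\leq Q^+_\nu+\tau^2r/2 .
\]
If $\nu$ is not terminal, then we also have, at every pair $(b,i)$:
\begin{equation}\label{eq:sandwich}
  (1-\tau)Q^-_{\nu_0}+\tau Q^-_{\nu_1}-M_\nu
  \leq L_\nu(\Phi_{\nu_0},\Phi_{\nu_1})
  \leq(1-\tau)Q^+_{\nu_0}+\tau Q^+_{\nu_1}+3M_\nu .
\end{equation}
\end{lemma}

\begin{proof}
We argue by induction on the height, the terminal case being clear. Write $M=M_\nu$. The errors
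allowed for $\nu_0$ and $\nu_1$ are $\tau^3r/2$ and $\tau^2r/2$. Their average with weights
$1-\tau$ and $\tau$ is at most $M$. Together with Lemma~\ref{lem:lam}~\ref{it:approx}, this
gives~\eqref{eq:sandwich}.

By~\eqref{eq:sandwich} and Lemma~\ref{lem:split}~\ref{it:lower}, each term of the
minimum~\eqref{eq:Phi} is at least $Q^-_\nu(a,i)-M\log n-M$. By~\eqref{eq:sandwich}
and~\eqref{eq:diag}, the term $b=i$ is at most $Q^+_\nu(a,i)+4M$. Thanks to~\eqref{eq:B}, both
errors are at most $BM/2=\tau^2r/2$.
\end{proof}

\subsection{Expected defects}

We set $\bar x_i=x_i+1/n$ and $D=16e^4$.

\begin{proposition}\label{prop:ind}
If $(a,i)$ is regular for $\nu=(\Lambda,r)$ and $\Lambda\bar x_i<\tau/4$, then:
\begin{equation}\label{eq:ind}
  \E\big[\gamma_{M_\nu}\big(\partial_i\Phi_\nu(a,\cdot)\big)\big]
  \leq16\,B^4\,D^{h(\nu)}\,\Lambda\,\bar x_i .
\end{equation}
\end{proposition}

\begin{proof}
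We write $M=M_\nu$ and argue by induction on the height. There are three cases.

\medskip
\emph{Suppose first that $\Lambda\bar x_i\geq\tau^2/8$.} By Lemma~\ref{lem:acc}, we have
$\Phi_\nu(a,j)\leq Q^+_\nu(a,j)+\tau^2r/2$ for all $j$. As $(a,i)$ is regular, we also have
$\Phi_\nu(a,i)\geq Q^+_\nu(a,i)-\tau^2r/2$. Lemmas~\ref{lem:defect}~\ref{it:compare}
and~\ref{lem:Qdefect} then give:
\[
  \partial_i\Phi_\nu(a,\cdot)\leq2\Lambda rx_i+\tau^2r\leq\tau r=B^2M .
\]
So the left-hand side of~\eqref{eq:ind} is at most $2B^2$, which is at most
$16B^4\Lambda\bar x_i$.

\medskip
\emph{Suppose next that $\Lambda\bar x_i<\tau^2/8$ and that $\nu$ is terminal.} Since
$\bar x_i\geq1/n$, we have $\Lambda<n$, and thus $r=B^4$. Lemma~\ref{lem:Qdefect} and the
inequality $\gamma_M(y)\leq2y$ bound the left-hand side of~\eqref{eq:ind} by $4B^4\Lambda x_i$.

\medskip
\emph{Suppose finally that $\Lambda\bar x_i<\tau^2/8$ and that $\nu$ is not terminal.} Let $f$
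be the deterministic function~\eqref{eq:f}. Let $\cn$ be the set~\eqref{eq:N} built from $f$
and the shifts $\xi_b=\xi_{\nu,b}$.

We first check that the elements of $\cn$ give regular pairs. By~\eqref{eq:diag} and the
regularity of $(a,i)$, we have $f(i)\leq Q^-_\nu(a,i)+M$. For $b\in\cn$, we deduce
from~\eqref{eq:B} that:
\[
  f(b)\leq f(i)+\xi_b+4M\leq Q^-_\nu(a,i)+M(\log n+5)\leq Q^-_\nu(a,i)+\tau^2r/8 .
\]
By Lemma~\ref{lem:split}~\ref{it:regular}, the pair $(b,i)$ is regular for both children.

We now check that the minimum~\eqref{eq:Phi} is attained in $\cn$. Write its $b$-th term as
$F(b)-\xi_b$. By~\eqref{eq:sandwich}, we have $F\geq f-M$ on $[N]$. On $\cn$ we also have
$F\leq f+3M$, because $Q^+$ and $Q^-$ agree at regular pairs. Let $b^*$ minimize $F-\xi$ and let
$b^\circ$ minimize $f-\xi$. As $b^\circ\in\cn$, we get:
\[
  f(b^*)-\xi_{b^*}\leq F(b^*)-\xi_{b^*}+M\leq F(b^\circ)-\xi_{b^\circ}+M
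  \leq f(b^\circ)-\xi_{b^\circ}+4M .
\]
Thus $b^*\in\cn$.

Up to additive constants, the potentials in the minimum~\eqref{eq:Phi} are
$\Psi_b=L_\nu(\Phi_{\nu_0}(b,\cdot),\Phi_{\nu_1}(b,\cdot))$. By the comment after
Lemma~\ref{lem:defect}, we have $\partial_i\Phi_\nu(a,\cdot)\leq\partial_i\Psi_{b^*}$. The set
$\cn$ depends only on the shifts of $\nu$, so it is independent of the potentials $\Psi_b$.
Therefore:
\begin{equation}\label{eq:union}
  \E\big[\gamma_M(\partial_i\Phi_\nu(a,\cdot))\big]
  \leq\E\Big[\sum_{b\in\cn}\gamma_M(\partial_i\Psi_b)\Big]
  =\sum_{b\in[N]}\P(b\in\cn)\;\E\big[\gamma_M(\partial_i\Psi_b)\big].
\end{equation}

Let $b$ be such that $\P(b\in\cn)>0$. Regularity is a deterministic property, so $(b,i)$ is
regular for both children. Since $2B\Lambda\bar x_i<\tau/4$, the induction hypothesis applies to
both of them. Moreover, we have $M_{\nu_0}\leq M=M_{\nu_1}$, and so
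$\gamma_M\leq\gamma_{M_{\nu_0}}$. Applying Lemma~\ref{lem:lam}~\ref{it:lamdefect} conditionally
on $(\Phi_{\nu_0},\Phi_{\nu_1})$, we obtain:
\[
  \E\big[\gamma_M(\partial_i\Psi_b)\big]
  \leq16B^4D^{h(\nu)-1}\big(2\Lambda+3\tau\cdot2B\Lambda\big)\,\bar x_i
  =8\cdot16B^4D^{h(\nu)-1}\Lambda\,\bar x_i .
\]
Plugging this bound and Lemma~\ref{lem:shift} into~\eqref{eq:union} gives~\eqref{eq:ind}, as
$2e^4\cdot8=D$.
\end{proof}

\subsection{Proof of Theorem~\ref{th:round}}

Set $R=3n^2$, so that $|P_i-P_a|\leq R$ under every local law.

\subsubsection{The bound on the defects}

We claim that every pair $(a,i)$ is regular for the root. Write $r=B^J$ and
$G=G_{\nu_\star}(a,i;\cdot)$. Since $G(R+\log2)\leq1$, we have $Q^-_{\nu_\star}(a,i)\leq R+2$. Let
$t$ attain this minimum. We have $2\min(r,-R-t)\leq G(t)<2r$, and thus $t\geq-R-G(t)/2$.
Therefore $R+2\geq t+G(t)\geq-R+G(t)/2$, which gives:
\[
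  G(t)\leq4R+4\leq16n^2\leq\tau r/2 .
\]
This proves the claim.

If $2\bar x_i<\tau/4$, then Proposition~\ref{prop:ind} and~\eqref{eq:height} yield, for
$p=\Phi_{\nu_\star}(1,\cdot)$:
\[
  \E[\min(1,\partial_ip)]\leq32\,B^4\,D^{1+3\sqrt{\log n}}\;\bar x_i .
\]
Otherwise $1\leq8B\bar x_i$, and the same inequality is trivial. As
$B\leq65e^{\sqrt{\log n}}$, this proves~\eqref{eq:round}.

\subsubsection{The running time}

The numbers $B$, $\Lambda$ and $r$ are bounded by a polynomial in $n$. Let us compute
$Q^+_\nu(a,i)$ to a given inverse polynomial accuracy. The function $G=G_\nu(a,i;\cdot)$ is an
explicit sum of polynomially many terms, and it is $\Lambda$-Lipschitz. It equals $\Lambda r$ at
$-R-r$, and it is at most $1$ at $t_+=R+\log\Lambda$.

Consider $t\leq t_++1$ such that $G(t)\leq\Lambda r/2$. The event $\{s(P_i-P_a-t)<r\}$ has
probability at least $1/2$, and we always have $s'(P_i-P_a-t)\geq e^{-2R-1}/(2\Lambda)$. Thus
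$G'(t)\leq-e^{-2R-1}/4$ for almost all such $t$. Consequently, the equation $G(t)=\tau r$ has a
unique solution $t_\circ$, which lies in $[-R-r,t_+]$. Bisection with polynomially many bits
locates it. The number $Q^+_\nu(a,i)$ is then the minimum on $[t_\circ,t_++1]$ of the Lipschitz
function $t+G(t)$, and a grid of polynomial size approximates it. In particular $Q^+_\nu$ is
polynomially bounded, and so is $\Phi_\nu$ by~\eqref{eq:Phi}.

In the definition of $S(z)$, only the integers $m$ such that $|z-mBM|\leq2BM$ matter, because
$s(u)-\tau u\geq\tau|u|$ and $S(z)\leq\tau z+2M$. Formula~\eqref{eq:Phi} therefore takes $O(N^3)$
operations for each type. For the supremum norm, it is $1$-Lipschitz in each of $Q^+_\nu$, the
shifts, the variable $U$ and the pair $(\Phi_{\nu_0},\Phi_{\nu_1})$. So numerical errors only add
up over the $h(\nu_\star)+1$ levels. It suffices to generate the variables $U$ and $\xi$ to
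inverse polynomial accuracy. This ends the proof. \qed

\section{Consequences and a lower bound}\label{sec:conseq}

In this section, we write $\alpha(n)=e^{A\sqrt{\log n}}$.

\subsection{Two variants of the guarantee}

\begin{corollary}\label{cor:pure}
In the setting of Theorem~\ref{th:main}, the following holds.
\begin{propenum}
\item\label{it:pure} If $\ell<R_0$ and $n\,(1-\ell/R_0)\min_i\mu_i\geq1$, then
  $\E[C(\eta)]\leq2\alpha(n)\,\Cinf(\ell)$.
\item\label{it:01} For $\varepsilon>0$, one obtains from $\eta$ a strategy $\eta'\in\{0,1\}^N$
  such that $R_e(\eta')\leq(1+\varepsilon)\ell$ and
  $\E[C(\eta')]\leq(1+1/\varepsilon)\,\alpha(n)\,(\Cinf(\ell)+1/n)$.
\end{propenum}
\end{corollary}

Property~\ref{it:01} concerns the removal of vertices from a directed weighted network. It is a
counterpart, with a larger factor, of the undirected result of~\cite{Saha}.

\begin{proof}
Every strategy $\zeta$ satisfies $R_e(\zeta)\geq R_0\min_i\zeta_i$. Hence
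$\Cinf(\ell)\geq(1-\ell/R_0)\min_i\mu_i$, which gives~\ref{it:pure}. For~\ref{it:01}, set
$\eta'_i=1$ if $\eta_i\geq1/(1+\varepsilon)$ and $\eta'_i=0$ otherwise. Then
$\eta'_i\leq(1+\varepsilon)\eta_i$ and $1-\eta'_i\leq(1+1/\varepsilon)(1-\eta_i)$.
\end{proof}

\subsection{Negative cycles and cuts}\label{sec:graphs}

Removing the negative cycles of a directed graph amounts to repairing an infeasible system of
difference constraints; see~\cite{BGMM} for the parameterized complexity of this problem.

\begin{corollary}\label{cor:neg}
Consider a directed graph on $N\geq2$ vertices, with integer arc lengths $w_{ij}\in[-W,W]$ and
vertex costs $c_i\in\{1,\ldots,W\}$. In time polynomial in $N$ and $W$, one can find a random
set of vertices which meets every negative cycle, and whose expected cost is at most
$4\alpha(N^2W)$ times the optimum.
\end{corollary}

\begin{proof}
We may assume that there is a negative cycle, so that the optimum $c_{\mathrm{opt}}$ is at least
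$1$. Set $\lambda=(2N)^N$. Let $K_{ij}=\lambda^{-w_{ij}}$ if $(i,j)$ is an arc, and $K_{ij}=0$
otherwise. Take $\ell=N$, $n=N^2W$ and $\mu_i=c_i/c$, where $c=\sum_jc_j\leq n$. The assumptions
of Theorem~\ref{th:main} hold, as $2N\leq2^N$.

Let $X$ be an optimal set. Shortest paths provide numbers $d_i$ such that $w_{ij}\geq d_j-d_i$ on
all the arcs avoiding $X$. With $v_i=\lambda^{d_i}$, we get $\sum_{j\notin X}K_{ij}v_j\leq Nv_i$
for $i\notin X$. Vaccinating $X$ entirely thus reaches the level $N$, and so
$\Cinf(N)+1/n\leq2c_{\mathrm{opt}}/c$.

Conversely, let $R_e(\eta)\leq N$. Suppose that $\eta_i>1/2$ at all the vertices of a simple
negative cycle with $m$ arcs. Then $R_e(\eta)^m>\lambda2^{-m}\geq N^m$, which is impossible. So
the set $\{i\,\colon\eta_i\leq1/2\}$ meets every negative cycle. Its cost is at most
$2c\,C(\eta)$, and Theorem~\ref{th:main} concludes the proof.
\end{proof}

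\begin{example}[Two edge deletion problems]
To delete edges rather than vertices, subdivide each edge by a new vertex of cost $1$. Give every
other vertex a cost larger than the number of edges. If the output contains such a vertex,
replace it by the set of all the new vertices, which is cheaper.

For a \emph{length-bounded cut}, one must destroy all the paths with at most $k$ edges from a
source to a sink. Give length $1$ to each subdivided edge, and add an arc of length $-k-1$ from
the sink to the source. To destroy all the \emph{paths with $k$ arcs in an acyclic graph}, give
length $-1$ to each subdivided arc. Then add one more vertex, with an arc of length $k-1$ to each
original vertex and an arc of length $0$ from each original vertex.

In both cases, the negative cycles correspond to the paths to be destroyed, and one may assume
that $k$ is at most the number $N$ of original vertices. Corollary~\ref{cor:neg} gives the ratio
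$e^{O(\sqrt{\log N})}$, with no change to the parameter $k$.
\end{example}

\subsection{A constant factor is out of reach}

A \emph{feedback vertex set} of a directed graph is a set of vertices which meets every cycle.
Approximating its minimum size within any fixed constant is NP-hard. This was shown by
Svensson~\cite{Svensson} under the Unique Games Conjecture, and unconditionally in the
preprint~\cite{OpenAI}. The next result depends on this hardness theorem, which is used nowhere
else in the paper.

\begin{proposition}\label{prop:hard}
If Theorem~\ref{th:main} holds with a constant in place of $e^{A\sqrt{\log n}}$, then
$\mathrm{NP}\subset\mathrm{BPP}$. This remains true if one only considers $\ell=1$, equal sizes
$\mu_i$, and matrices with entries in $\{0,2\}$.
\end{proposition}

\begin{proof}
Let $K$ be twice the adjacency matrix of a directed graph on $N\geq3$ vertices, whose smallest
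feedback vertex set has size $\phi\geq1$. Take $\mu_i=1/N$, $\ell=1$ and $n=N$. Vaccinating a
feedback vertex set makes $K\diag(\eta)$ nilpotent, so $\Cinf(1)\leq\phi/N$. Conversely, if
$R_e(\eta)\leq1$, then $\{i\,\colon\eta_i\leq1/2\}$ is a feedback vertex set of size at most
$2NC(\eta)$. A constant $\kappa$ in~\eqref{eq:main} would thus produce a feedback vertex set of
expected size at most $4\kappa\phi$. By Markov's inequality, this is an $8\kappa$-approximation
with probability at least $1/2$, and repetition makes the failure probability small.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Baier} G.~Baier, T.~Erlebach, A.~Hall, E.~K\"ohler, P.~Kolman, O.~Pangr\'ac,
H.~Schilling and M.~Skutella. Length-bounded cuts and flows. \emph{ACM Trans. Algorithms} 7
(2010).

\bibitem{BGMM} K.~B\'erczi, A.~G\"oke, L.~M.~Mendoza-Cadena and M.~Mnich. Resolving
infeasibility of linear systems: a parameterized approach. arXiv:2209.02017 (2022).

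\bibitem{Cairns} A.~J.~G.~Cairns. Epidemics in heterogeneous populations: aspects of optimal
vaccination policies. \emph{IMA J. Math. Appl. Med. Biol.} 6 (1989).

\bibitem{DDZ} J.-F.~Delmas, D.~Dronnier and P.-A.~Zitt. Effective reproduction number:
convexity, invariance and cordons sanitaires. arXiv:2110.12693 (2021).

\bibitem{Friedland} S.~Friedland. Convex spectral functions. \emph{Linear Multilinear Algebra} 9
(1981).

\bibitem{HL} A.~N.~Hill and I.~M.~Longini. The critical vaccination fraction for heterogeneous
epidemic models. \emph{Math. Biosci.} 181 (2003).

\bibitem{HJ} R.~A.~Horn and C.~R.~Johnson. \emph{Matrix Analysis}, second edition. Cambridge
University Press, 2013.

\bibitem{KKR} S.~Kalantarzadeh, N.~Klein and V.~Reis. A randomized rounding approach for DAG
edge deletion. arXiv:2507.07943 (2025).

\bibitem{Kingman} J.~F.~C.~Kingman. A convexity property of positive matrices. \emph{Quart. J.
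Math.} 12 (1961).

\bibitem{MLO} Q.~Ma, Y.-Y.~Liu and A.~Olshevsky. Optimal vaccine allocation for pandemic
stabilization. arXiv:2109.04612 (2021).

\bibitem{McShane} E.~J.~McShane. Extension of range of functions. \emph{Bull. Amer. Math. Soc.}
40 (1934).

\bibitem{MPX} G.~L.~Miller, R.~Peng and S.~C.~Xu. Parallel graph decompositions using random
shifts. \emph{Proc. SPAA} (2013).

\bibitem{Muller} S.~M\"uller. Variational models for microstructure and phase transitions.
\emph{Lecture Notes in Math.} 1713, Springer, 1999.

\bibitem{OpenAI} OpenAI. Constant-factor hardness of directed feedback vertex set. Preprint,
\texttt{github.com/openai/math} (2026).

\bibitem{Preciado} V.~M.~Preciado, M.~Zargham, C.~Enyioha, A.~Jadbabaie and G.~J.~Pappas.
Optimal resource allocation for network protection against spreading processes. \emph{IEEE Trans.
Control Netw. Syst.} 1 (2014).

\bibitem{RU} R.~T.~Rockafellar and S.~Uryasev. Optimization of conditional value-at-risk.
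\emph{J. Risk} 2 (2000).

\bibitem{Saha} S.~Saha, A.~Adiga, B.~A.~Prakash and A.~K.~S.~Vullikanti. Approximation
algorithms for reducing the spectral radius to control epidemic spread. arXiv:1501.06614 (2015).

\bibitem{SA} H.~D.~Sherali and W.~P.~Adams. A hierarchy of relaxations between the continuous
and convex hull representations for zero-one programming problems. \emph{SIAM J. Discrete Math.}
3 (1990).

\bibitem{SB} K.~D.~Smith and F.~Bullo. Convex optimization of the basic reproduction number.
\emph{IEEE Trans. Automat. Control} 68 (2023).

\bibitem{Svensson} O.~Svensson. Hardness of vertex deletion and project scheduling.
\emph{Theory Comput.} 9 (2013).

\end{thebibliography}

\end{document}
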